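# A heat flow for diffeomorphisms of arbitrary closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andrews and Carapetis proved that the flow $\partial_tu=\tau(u)/(\lambda_1+\lambda_2)^2$ deforms every diffeomorphism between flat 2-tori, through diffeomorphisms, to a harmonic one. We prove this for all closed surfaces with arbitrary metrics. There is no assumption on genus, orientability, curvature or the size of the initial map. The convergence is exponential, and the flow is a strong deformation retraction of the space of diffeomorphisms onto the harmonic diffeomorphisms.

## 1. Introduction

Let $(M,g)$ and $(N,h)$ be closed connected Riemannian surfaces. For a smooth map $u:M\to N$, let $\tau(u)$ be its tension field, $E(u)=\frac12\int|du|^2\,dA$ its energy, and $\lambda_1\le\lambda_2$ the singular values of $du$. The harmonic map heat flow does not preserve diffeomorphisms. Andrews and Carapetis [AC] therefore introduced the flow

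$$\partial_tu=\frac{\tau(u)}{(\lambda_1+\lambda_2)^2},\qquad u(\cdot,0)=u_0. \tag{1}$$

### Previous results

- For **flat tori**, [AC] proves that (1) exists for all time, preserves diffeomorphisms, and converges smoothly to an affine map.
- Carapetis's thesis [Ca] obtains a deformation retraction in the flat case. On curved surfaces it proves regularity estimates **assuming** two-sided bounds on the singular values, and leaves those bounds open. To my knowledge, [AC] and [Ca] are the best previous results on (1).
- Mean curvature flow deforms **area-preserving** diffeomorphisms between surfaces of equal constant curvature to minimal Lagrangian maps (Wang [Wa], Smoczyk [Smo]). Lee [Le] recently allowed variable curvature by also evolving both metrics by Ricci flow. The limit maps are in general not harmonic.
- Harmonic diffeomorphisms exist in the homotopy class of any diffeomorphism. This is due to Schoen–Yau [SY] and Sampson for negatively curved targets, and to Jost–Schoen [JS], by a variational method, for arbitrary metrics. These results do not provide a flow.

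### The new result

Fix an isometric embedding $N\subset\mathbb R^m$. Write $K_M,K_N$ for the Gauss curvatures, and give $\operatorname{Diff}(M,N)$ the $C^\infty$ topology.

**Theorem 1.** *Let $M$ and $N$ be closed connected surfaces with arbitrary smooth Riemannian metrics, and let $u_0\in\operatorname{Diff}(M,N)$.*

**(a)** *Equation (1) has a unique smooth solution on $M\times[0,\infty)$, and every $u(t)$ is a diffeomorphism.*

**(b)** *There is a harmonic diffeomorphism $u_\infty$ such that $\|u(t)-u_\infty\|_{C^k}\le C_ke^{-ct}$ for every $k$. The rate $c>0$ depends only on $M$, $N$ and an upper bound for $E(u_0)$.*

**(c)** *The map $(u_0,t)\mapsto u(t)$ is continuous on $\operatorname{Diff}(M,N)\times[0,\infty]$. It is a strong deformation retraction onto the set of harmonic diffeomorphisms. It commutes with conformal automorphisms of $M$ and with isometries of $N$.*

**(d)** *With $\kappa=\min K_N$, the quantity*
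$$e^{\kappa t}\max_M\frac{(\lambda_2-\lambda_1)^2}{\lambda_1\lambda_2}$$
*is nonincreasing. In particular, if $K_N\ge0$, the quasiconformal dilatation never increases.*

The proof does not assume that a harmonic diffeomorphism exists, so it gives a parabolic proof of the existence statement in [JS]. For the round sphere, (c) retracts the diffeomorphism group onto the conformal group, which gives Smale's theorem [Sm]. For a hyperbolic surface, (c) and the uniqueness of harmonic maps give the Earle–Eells contractibility theorem [EE].

No such theorem can hold in all dimensions. For $n\ge6$, the flat torus $T^n$ has diffeomorphisms that are homotopic but not isotopic to the identity [Ha].

### Method

In the flat case the maximum principle bounds the singular values uniformly in time. The curvature terms destroy that argument. We replace it with three steps.

1. We show that $\log\lambda_1$ is a supersolution up to curvature terms, with no gradient terms. A nonlocal barrier then keeps $\lambda_1$ positive on finite time intervals (§3). This leads to global existence (§4).
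2. We prove a uniform Sobolev inequality for the evolving metric $(\lambda_1+\lambda_2)^2g$. It uses the injectivity of $u$ but no pointwise bound on $du$, and it forces the speed to become small (§5).
3. Diffeomorphisms of small speed are precompact modulo conformal maps and satisfy a coercivity inequality (§6). This yields time-independent bounds and convergence (§7).

The use of the rotation angle of $du$ in §4 follows [AC]. Other borrowed ideas are credited where they appear.

## 2. Setup and basic identities

### Reductions and local theory

The principal part of (1) is a positive scalar multiple of the Laplacian. Its coefficient is a smooth function of the 1-jet wherever $du$ is invertible. We use the standard local theory of such systems (see [Ba] and [Ta, Ch. 15]). There is a unique maximal smooth solution with $du$ invertible, defined on an interval $[0,T)$. On compact time intervals it depends continuously on $u_0$ in $C^\infty$. Each $u(t)$ is a covering map homotopic to $u_0$, hence a diffeomorphism.

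If the surfaces are nonorientable, lift $u_0$ canonically to the orientation double covers. By uniqueness, the solution commutes with the deck involutions and descends. We may therefore assume that **$M$ and $N$ are oriented and all diffeomorphisms preserve orientation**.

### Notation

Let $j$ be rotation by $\pi/2$ on either surface, and let $J$ be the signed Jacobian of $u$. The maps
$$du^+=du-j\,du\,j,\qquad du^-=du+j\,du\,j$$
are complex linear and antilinear, respectively. Their operator norms $r$ and $s$ satisfy $r^2=|du|^2+2J$ and $s^2=|du|^2-2J$. If $J\ge0$, then $r=\lambda_1+\lambda_2$ and $s=\lambda_2-\lambda_1$.

Where $r>0$, put
$$\rho=\log r,\qquad F=r^{-2},\qquad V=F\tau(u),\qquad d\mu=r^2dA,\qquad P=\partial_t-F\Delta .$$
Thus (1) reads $\partial_tu=V$. Both $V$ and $\mu$ are unchanged by a conformal change of $g$. This gives the equivariance in Theorem 1(c). For a diffeomorphism, writing $|N|$ for the area of $N$, we have
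$$4|N|\le\mu(M)=2E(u)+2|N|. \tag{2}$$

Write $du^+=rR$, where $R:TM\to u^*TN$ is an orientation-preserving isometry. Define a 1-form $\alpha$, a function $\alpha_0$ and a vector field $Z$ by
$$\nabla R=\alpha\otimes jR,\qquad \nabla_tR=\alpha_0\,jR,\qquad Z=\nabla\rho+j\alpha^\sharp .$$
Given a positive orthonormal frame $e_1,e_2$, set
$$v_i=Re_i,\qquad u^a_{ik}=\langle\nabla du(e_i,e_k),v_a\rangle,\qquad V^a_k=\langle\nabla_kV,v_a\rangle .$$

For a section $Y$ of $u^*TN$, set
$$\mathcal RY=K_N\sum_k\big(|du\,e_k|^2Y-\langle Y,du\,e_k\rangle\,du\,e_k\big),\qquad I_u(Y)=\int\big(|\nabla Y|^2-\langle\mathcal RY,Y\rangle\big)dA .$$
Then $|\mathcal RY|\le Cr^2|Y|$. If $u$ is harmonic, $I_u$ is the second variation of $E$. The usual commutation formulas are
$$\nabla\tau=\Delta\,du+\mathcal R\,du-K_M\,du,\qquad \nabla_t\tau=\Delta V+\mathcal RV, \tag{3}$$
where $\Delta$ is the rough Laplacian.

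**Lemma 2.** *For any smooth map, on the set where $r>0$,*
$$\tau=rRZ,\qquad \operatorname{div}Z=\Delta\rho-K_M+K_NJ. \tag{4}$$
*Along the flow,*
$$r^2\partial_t\rho=\Delta\rho-K_M+K_NJ-|Z|^2, \tag{5}$$
$$r^2\alpha_0=\operatorname{div}\alpha,\qquad |\partial_tr|\le\sqrt2\,|\nabla V|. \tag{6}$$

*Proof.* Differentiate $du^+=rR$ in space and time, and evaluate on $e_1$. This gives
$$r\rho_k=u^1_{1k}+u^2_{2k},\quad r\alpha_k=u^2_{1k}-u^1_{2k},\quad \partial_tr=V^1_1+V^2_2,\quad r\alpha_0=V^2_1-V^1_2 .$$
The third identity gives the inequality in (6). Since $Z=(\rho_1-\alpha_2,\ \rho_2+\alpha_1)$, the first two give $\tau=rRZ$.

The form $\alpha$ is the difference of the connection forms of the frames $v_i$ and $e_i$. Hence $d\alpha=(K_M-K_NJ)\,dA$, which gives the formula for $\operatorname{div}Z$. We also have $\nabla_1Z_2-\nabla_2Z_1=\operatorname{div}\alpha$.

Finally, $V=r^{-1}RZ$, so $r\nabla_kV=R(\nabla_kZ-\rho_kZ+\alpha_kjZ)$. Therefore
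$$r(V^1_1+V^2_2)=\operatorname{div}Z-(\rho_1-\alpha_2)Z_1-(\rho_2+\alpha_1)Z_2=\operatorname{div}Z-|Z|^2,$$
$$r(V^2_1-V^1_2)=\operatorname{div}\alpha-(\rho_1-\alpha_2)Z_2+(\rho_2+\alpha_1)Z_1=\operatorname{div}\alpha .\qquad\blacksquare$$

## 3. The singular values

**Lemma 3.** *Along the flow, wherever $\lambda_1<\lambda_2$,*
$$P\log\lambda_1\ge F(K_N\lambda_2^2-K_M),\qquad P\log\lambda_2\le F(K_N\lambda_1^2-K_M). \tag{7}$$
*Moreover, suppose that $t_0>0$ and that a smooth function $\varphi$ satisfies $\varphi\le\log\lambda_1$ on $M\times[0,t_0]$, with equality at $(x_0,t_0)$. Then at that point, whether or not $\lambda_1=\lambda_2$,*
$$P\varphi\ge F(K_N\lambda_2^2-K_M). \tag{8}$$

*Proof.* At a point where $\lambda_1<\lambda_2$, choose the frame so that $du\,e_i=\lambda_iv_i$. For a matrix $A$ of positive determinant we have $\lambda_1=(r-s)/2$, where
$$r^2=(A^1_1+A^2_2)^2+(A^2_1-A^1_2)^2,\qquad s^2=(A^2_2-A^1_1)^2+(A^2_1+A^1_2)^2 .$$
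Differentiate these expressions along geodesics through the point, using parallel frames. We find $p:=\nabla\lambda_1=(u^1_{11},u^1_{12})$ and
$$\Delta\lambda_1=(\Delta\,du)^1_1+\sum_k\left[\frac{(u^2_{1k}-u^1_{2k})^2}{2r}-\frac{(u^2_{1k}+u^1_{2k})^2}{2s}\right].$$
By (3),
$$r^2\partial_t\lambda_1=r^2V^1_1=(\Delta\,du)^1_1-\frac2r(u^1_{11}+u^2_{12})(u^1_{11}+u^1_{22})+\lambda_1(K_N\lambda_2^2-K_M).$$
Put $\eta=(u^2_{12}+u^1_{22},\,-u^2_{11}-u^1_{12})$. Then
$$|\eta+2p|^2=4(u^1_{11}+u^2_{12})(u^1_{11}+u^1_{22})+\sum_k(u^2_{1k}-u^1_{2k})^2,$$
and so
$$r^2P\lambda_1=\frac{|\eta|^2}{2s}-\frac{|\eta+2p|^2}{2r}+\lambda_1(K_N\lambda_2^2-K_M).$$
Since $r=s+2\lambda_1$, the Cauchy–Schwarz inequality gives
$$\frac{|\eta+2p|^2}{r}\le\frac{|\eta|^2}{s}+\frac{|2p|^2}{2\lambda_1}.$$
The quadratic terms in $r^2P\lambda_1$ are therefore at least $-|p|^2/\lambda_1$. As $P\log\lambda_1=P\lambda_1/\lambda_1+F|p|^2/\lambda_1^2$, the first inequality in (7) follows.

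For $\lambda_2$, exchange the indices $1,2$ and replace $s$ by $-s$. With $p'=\nabla\lambda_2$ and the corresponding vector $\eta'$, the quadratic terms become
$$-\frac{|\eta'|^2}{2s}-\frac{|\eta'+2p'|^2}{2r}\le-\frac{|2p'|^2}{2(r+s)}=-\frac{|p'|^2}{\lambda_2}.$$
This gives the second inequality in (7).

If $\lambda_1<\lambda_2$ at $(x_0,t_0)$, then $P(\log\lambda_1-\varphi)\le0$ there, and (8) follows from (7).

Suppose instead that $\lambda_1=\lambda_2$ there. At time $t_0$ we have $0\le s\le r-2e^\varphi$. The right side is smooth and vanishes at $x_0$, so it vanishes to second order. Hence $\nabla du^-=0$ at $x_0$. Since $\tau=\operatorname{div}du^-$, we get $Z=0$ at $(x_0,t_0)$. Also $\rho-\log2\ge\log\lambda_1\ge\varphi$, with equality at that point. By (5),
$$P\varphi\ge P\rho=F(K_NJ-K_M)=F(K_N\lambda_2^2-K_M).\qquad\blacksquare$$

**Proof of Theorem 1(d).** Let $w=\log(\lambda_2/\lambda_1)$. Where $w>0$, (7) gives
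$$Pw\le-K_N\frac{\lambda_2-\lambda_1}{\lambda_2+\lambda_1}\le-\kappa\tanh\frac w2 .$$
The smooth function $s^2/J$ equals $4\sinh^2(w/2)$. At a positive spatial maximum it therefore satisfies $\partial_t(s^2/J)\le-\kappa\,s^2/J$. The maximum principle gives (d) on the interval of existence. $\blacksquare$

**Proposition 4.** *If $T<\infty$, then $\lambda_1$ and $\lambda_2$ lie between two positive constants on $M\times[0,T)$.*

*Proof.* Constants here may depend on $u_0$ and $T$. By (5) and $0<J\le r^2/4$, we have $P\rho\le C$ wherever $\rho\ge0$. Hence $\rho$ is bounded above.

For the lower bound, the difficulty is the term $-FK_M$ in (8), because $F$ is not yet known to be bounded. We cancel it with a potential.

Let $\mathcal G$ be the Green operator of $M$, with a constant added to its kernel to make the kernel nonnegative. It is bounded on $L^\infty$, and
$$\Delta\mathcal Gf=\mathcal G\Delta f=\bar f-f,$$
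where $\bar f$ is the mean of $f$. Choose $b>0$ with $4b|N|/|M|\ge\max K_M$, and put $\zeta=b\,\mathcal G(r^2)\ge0$. By (2),
$$\Delta\zeta\ge K_M-br^2 .$$
By (5), the positivity of $\mathcal G$ and the upper bound for $\rho$,
$$\partial_t\zeta=2b\,\mathcal G\big(\Delta\rho-K_M+K_NJ-|Z|^2\big)\le-2b\rho+C .$$
Thus $P\zeta\le-2b\rho-FK_M+C$.

Let $\varphi=\zeta-ae^{(2b+1)t}$, with $a>0$ so large that $\varphi<\log\lambda_1$ at $t=0$. Suppose there is a first point of contact. There $\rho\ge\log\lambda_1=\varphi\ge-ae^{(2b+1)t}$. Using (8) and $F\lambda_2^2\le1$, we get
$$-\max|K_N|\le P\varphi+FK_M\le-2b\rho+C-(2b+1)ae^{(2b+1)t}\le C-a .$$
Since $C$ does not depend on $a$, this is impossible for large $a$. Hence $\log\lambda_1\ge-ae^{(2b+1)T}$. $\blacksquare$

## 4. Regularity and global existence

Suppose $r$ lies between two positive constants. In a fixed finite isothermal atlas, $P$ is then uniformly parabolic. We use two results of Krylov and Safonov ([KS]; see [Li, Ch. VII]). Their constants require no continuity bound on $F$.

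**(KS1)** If $f$ and $Pf$ are bounded on $M\times[t_0,t_1)$, then for each $\delta>0$, $f$ satisfies a uniform parabolic Hölder estimate on $M\times[t_0+\delta,t_1)$.

**(KS2)** Let $Q_\delta=B_\delta(x_1)\times(t_1-\delta^2,t_1]$ and $Q'_\delta=B_\delta(x_1)\times(t_1-5\delta^2,t_1-4\delta^2)$. Suppose that $f\ge0$ and $Pf\ge-K$ on $Q_{4\delta}$, where $K\ge0$. If $f\ge\ell$ on at least half of $Q'_\delta$, then $f\ge c\ell-CK\delta^2$ on $Q_\delta$.

As an $\mathbb R^m$-valued map, $u$ satisfies
$$Pu=-F\sum_k\mathrm{II}(du\,e_k,du\,e_k), \tag{9}$$
where $\mathrm{II}$ is the second fundamental form of $N$.

**Lemma 5.** *Suppose $r\ge\Lambda^{-1}$ and $\|u(t)\|_{C^{1,\beta}}\le\Lambda$ for $t\in[t_0,t_1)$, where $t_1\le\infty$. Then $\|u(t)\|_{C^k}\le C(M,N,k,\Lambda,\beta,\delta)$ for $t\in[t_0+\delta,t_1)$.*

*Proof.* By (9) and (KS1), $u$ is uniformly Hölder continuous in time. Interpolating with the $C^{1,\beta}$ bound shows that $du$ is uniformly Hölder continuous in space and time. The same then holds for $F$ and for the right side of (9). Both are smooth functions of the 1-jet of $u$. Repeated application of the interior Schauder estimates to the components of (9) bounds all derivatives. $\blacksquare$

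**Proof of Theorem 1(a).** Suppose $T<\infty$. By Proposition 4, $P$ is uniformly parabolic and the right side of (9) is bounded.

*Step 1: a Hölder continuous angle.* Let $\iota$ be the injectivity radius of $N$. By (KS1) there is $t_0<T$ such that $d(u(x,t),u(x,t_0))\le\iota/2$ for all $x$ and all $t\in[t_0,T)$. Put
$$U=\{(x,y)\in M\times N:\ d(u(x,t_0),y)<\iota\}.$$
For $(x,y)\in U$, let $\Pi(x,y):T_xM\to T_yN$ be $R(x,t_0)$ followed by parallel transport along the minimizing geodesic. Then $\nabla\Pi=\omega\otimes j\Pi$ for a smooth 1-form $\omega$ on $U$.

The graph map $\gamma(x,t)=(x,u(x,t))$ stays in a compact subset of $U$. By homotopy lifting, $R=e^{\theta j}(\Pi\circ\gamma)$ for a smooth real function $\theta$ on $M\times[t_0,T)$ with $\theta(\cdot,t_0)=0$. Thus
$$\alpha=d\theta+\gamma^*\omega,\qquad \alpha_0=\partial_t\theta+\omega(\partial_t\gamma).$$
In the product metric, $\tau(\gamma)=(0,\tau(u))=r^2\partial_t\gamma$. Also
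$$\operatorname{div}(\gamma^*\omega)=\omega(\tau(\gamma))+\sum_k(\nabla\omega)(d\gamma\,e_k,d\gamma\,e_k).$$
In the identity $r^2\alpha_0=\operatorname{div}\alpha$, the terms containing $\tau(\gamma)$ cancel. What remains is
$$P\theta=F\sum_k(\nabla\omega)(d\gamma\,e_k,d\gamma\,e_k),$$
which is bounded. So $\theta$ is bounded by the maximum principle. By (KS1), it is uniformly $\beta$-Hölder for $t$ near $T$, for some $\beta\in(0,1)$. We also have $|\alpha-d\theta|\le C$.

*Step 2: $\rho$ is Hölder continuous.* By (5), $P\rho\le C$. Since $|Z|^2\le3|\nabla\rho|^2+3|\nabla\theta|^2+C$, (5) also gives
$$Pe^{-3\rho}\le Fe^{-3\rho}\big(3|Z|^2-9|\nabla\rho|^2\big)+C\le9Fe^{-3\rho}|\nabla\theta|^2+C .$$
Fix $(x_1,t_1)$ with $t_1<T$ close to $T$, and put $\theta_1=\theta(x_1,t_1)$. Then $P(\theta-\theta_1)^2\le C-2F|\nabla\theta|^2$. For a large fixed $C_1$, the function
$$\psi=e^{-3\rho}+C_1(\theta-\theta_1)^2$$
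therefore satisfies $P\psi\le C$.

For small $\delta$, let $\rho_+$ and $\rho_-$ be the supremum and infimum of $\rho$ on $Q_{4\delta}$. On that cylinder, $C_1(\theta-\theta_1)^2\le C_2\delta^{2\beta}$.

If $\rho\le(\rho_++\rho_-)/2$ on at least half of $Q'_\delta$, apply (KS2) to $\rho_+-\rho$. Otherwise apply it to $f=e^{-3\rho_-}+C_2\delta^{2\beta}-\psi$. Since $\rho$ is bounded, this function satisfies
$$c(\rho-\rho_-)\le f\le C(\rho-\rho_-)+C_2\delta^{2\beta}.$$
In either case,
$$\operatorname{osc}_{Q_\delta}\rho\le(1-c)\operatorname{osc}_{Q_{4\delta}}\rho+C\delta^{2\beta},$$
with constants independent of $(x_1,t_1)$ and $\delta$. Iteration [GT, Lemma 8.23] gives a uniform Hölder estimate for $\rho$, and hence for $F$, for $t$ near $T$.

*Step 3: continuation.* The interior parabolic $W^{2,1}_p$ estimates [Li, Ch. VII] now apply to (9) for every finite $p$. Taking $p>4$ bounds $u(t)$ in some $C^{1,\beta'}$. By Lemma 5 and (1), $u(t)$ converges smoothly as $t\to T$. By Proposition 4, the limit has invertible derivative. The solution therefore extends past $T$, a contradiction. $\blacksquare$

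## 5. A Sobolev inequality for the evolving metric

Fix $A_0>0$. From now on all diffeomorphisms satisfy $\mu(M)\le A_0$. Unless stated otherwise, constants depend only on $M$, $N$ and $A_0$. Set
$$S_p=\int|V|^p\,d\mu,\qquad H=\int|\nabla V|^2dA+S_2 .$$
These quantities and $I_u(V)$ are conformally invariant, and $S_2^2\le A_0S_4$. Along the flow,
$$\frac d{dt}E=-S_2. \tag{10}$$
By (2), the condition $\mu(M)\le A_0$ is therefore preserved.

The next lemma is an analogue of the Michael–Simon inequality, with $V$ in the role of the mean curvature.

**Lemma 6.** *If $u$ is a diffeomorphism with $S_2\le1$, then every Lipschitz function $f$ on $M$ satisfies*
$$\Big(\int f^2d\mu\Big)^{1/2}\le C\int\big(r^{-1}|\nabla f|+|f|\big)\,d\mu . \tag{11}$$

*Proof.* Measure lengths in $M$ with the metric $r^2g$, whose area measure is $\mu$. For this metric, $u$ is 1-Lipschitz. Choose $L_0>0$, smaller than the injectivity radius of $N$, such that $\psi_y=\frac12d(y,\cdot)^2$ satisfies $\nabla^2\psi_y\ge\frac12h$ on $B_{L_0}(y)$ for every $y\in N$.

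Let $\gamma\subset M$ be a smooth simple closed curve of length $L\le L_0$, and pick $y\in u(\gamma)$. The simple closed curve $u(\gamma)$ lies in $B_L(y)$, so it bounds a disc in that ball. The preimage of this disc is a disc $D$ with boundary $\gamma$. Since $|du|^2\ge r^2/2$, on $D$ we have
$$\Delta(\psi_y\circ u)\ge\big(\tfrac14-L|V|\big)r^2,\qquad |\nabla(\psi_y\circ u)|\le Lr .$$
The divergence theorem and $S_2\le1$ give
$$\tfrac14\mu(D)\le L^2+L\,\mu(D)^{1/2}.$$
Hence $\mu(D)\le25L^2$.

Now let $\Omega\subset M$ be an open set with smooth boundary of total length $L\le L_0$. Choose such a disc $D_i$ for each boundary component. The function $\mathbf 1_\Omega+\sum_i\mathbf 1_{D_i}$ does not change parity across any boundary component, so its parity is constant. Hence either $\Omega$ or its complement lies in $\bigcup_i\overline{D_i}$, and
$$\min\{\mu(\Omega),\mu(M\setminus\Omega)\}\le CL^2 .$$
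For $L>L_0$, the same inequality follows from $\mu(M)\le A_0$.

Let $f$ be smooth, with $\mu$-median $f_0$. By Minkowski's inequality and the coarea formula,
$$\|(f-f_0)_+\|_{L^2(\mu)}\le\int_{f_0}^\infty\mu(\{f>\ell\})^{1/2}d\ell\le C\int r^{-1}|\nabla f|\,d\mu .$$
The same bound holds for $(f-f_0)_-$. Finally, $|f_0|\,\mu(M)\le2\int|f|\,d\mu$, and $\mu(M)\ge4|N|$. This proves (11) for smooth $f$. The general case follows by approximation. $\blacksquare$

**Lemma 7.** *Along the flow, at any time when $S_2\le1$,*
$$S_4\le CS_2H,\qquad S_2'\le-2I_u(V)+CS_2^{1/2}H. \tag{12}$$
*There is $\varepsilon_0\in(0,1]$ such that, at any time when $S_2\le\varepsilon_0$,*
$$S_2'\le-H+CS_2,\qquad S_4'\le CS_4. \tag{13}$$

*Proof.* Let $H_4=\int|V|^2|\nabla V|^2dA+S_4$. Apply (11) to $|V|^2$ and to $|V|^3$, and use Cauchy–Schwarz. This gives
$$S_4\le CS_2H,\qquad S_6\le CS_2H_4 .$$
By (3), $\nabla_tV=F(\Delta V+\mathcal RV)-2(\partial_t\rho)V$. Also $\partial_t\,d\mu=2(\partial_t\rho)\,d\mu$. For $p=2,4$ we obtain
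$$S_p'=p\int|V|^{p-2}\langle V,\Delta V+\mathcal RV\rangle\,dA-2(p-1)\int(\partial_t\rho)|V|^p\,d\mu .$$
By (6), $|\partial_t\rho|\le\sqrt2\,r^{-1}|\nabla V|$. Integration by parts and Cauchy–Schwarz now give
$$S_2'\le-2I_u(V)+CH^{1/2}S_4^{1/2}\le-2I_u(V)+CS_2^{1/2}H,$$
$$S_4'\le-4H_4+CS_4+CH_4^{1/2}S_6^{1/2}\le-\big(4-CS_2^{1/2}\big)H_4+CS_4 .$$
This proves (12). Since $I_u(V)\ge H-CS_2$, it also proves (13) for small $\varepsilon_0$. $\blacksquare$

**Corollary 8.** *Every solution satisfies $\liminf_{t\to\infty}S_4=0$.*

*Proof.* By (10), $\int_0^\infty S_2\,dt<\infty$. With $C$ as in (13), choose $t_1$ such that
$$S_2(t_1)+C\int_{t_1}^\infty S_2\,dt<\varepsilon_0 .$$
By (13) and continuity, $S_2<\varepsilon_0$ for all $t\ge t_1$, and $\int_{t_1}^\infty H\,dt<\infty$. By (12), $\int_{t_1}^\infty S_4\,dt<\infty$. $\blacksquare$

## 6. Diffeomorphisms of small speed

This section concerns single maps rather than the flow. In an isothermal coordinate $z=x+iy$, write
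$$g=\sigma|dz|^2,\qquad u^*h=e\,|dz|^2+\Phi\,dz^2+\bar\Phi\,d\bar z^2 .$$
Then
$$4|\Phi|=\sigma rs,\qquad e-2|\Phi|=\sigma\lambda_1^2. \tag{14}$$
The Hopf differential $\Phi\,dz^2$ is holomorphic when $u$ is harmonic.

If $M$ is a sphere, fix distinct points $p_1,p_2,p_3\in M$ and distinct points $q_1,q_2,q_3\in N$. Call $u$ *normalized* if $u(p_i)=q_i$ for each $i$. Since $M$ is conformally the Riemann sphere, every diffeomorphism becomes normalized after precomposition with a Möbius transformation. In positive genus, call every diffeomorphism normalized.

**Lemma 9.** *Let $u_n$ be normalized diffeomorphisms with $S_4(u_n)\to0$. Then a subsequence is bounded in $C^{1,1/2}$ and converges in $C^1$ to a harmonic diffeomorphism.*

*Proof.* We use the estimate
$$\int|\tau|^4dA\le(\sup r)^6S_4. \tag{15}$$

*Step 1: $r_n$ is bounded.* We use the rescaling argument of [SU]. Suppose that, along a subsequence, $m_n=\max r_n=r_n(x_n)\to\infty$ and $x_n\to x_*$. Choose an isothermal coordinate with $\sigma(x_*)=1$, and put $\tilde u_n(z)=u_n(x_n+z/m_n)$.

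These maps are defined on Euclidean discs exhausting $\mathbb C$, on which $\tilde r_n\le2$ and $\tilde r_n(0)\to1$. By conformal invariance and (15), their tension fields tend to zero in $L^4$. By interior $W^{2,4}$ estimates, a subsequence converges in $C^1_{\rm loc}$ to a nonconstant harmonic map $\tilde u:\mathbb C\to N$. This map has finite energy and $J\ge0$.

Its Hopf differential is entire and integrable, hence zero. Since $s\le r$, (14) gives $s=0$, so $\tilde u$ is holomorphic. A finite-energy harmonic map extends smoothly across an isolated singularity [SU]. Thus $\tilde u$ extends to a nonconstant holomorphic map $S^2\to N$.

It follows that $N$ is a sphere and that $\tilde u(\mathbb C)$ contains at least two of the points $q_i$. A nonconstant holomorphic map has positive local degree at every point. So for large $n$, $\tilde u_n$ takes both of these values in a fixed bounded disc. Since $u_n$ is injective and normalized, two of the points $p_i$ lie within $O(1/m_n)$ of $x_n$. This is impossible.

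*Step 2: the limit.* By Step 1, (15) and elliptic estimates, $u_n$ is bounded in $W^{2,4}\subset C^{1,1/2}$. A subsequence converges in $C^1$ to a smooth harmonic map $v$ of degree one with $J\ge0$.

*Step 3: $v$ is a diffeomorphism.* This step is classical [EW, SY]. Harmonicity says that $dv^+$ is a holomorphic section of the line bundle $\operatorname{Hom}_{\mathbb C}(TM,v^*TN)$. This bundle has degree $\chi(N)-\chi(M)=0$. The section is not identically zero, because $\int J\,dA>0$. It therefore has no zeros, so $r>0$.

By (4), $\Delta\log r=K_M-K_NJ$. Where $s>0$, (14) gives $\Delta\log(rs)=2K_M$. On that set, $f=\log(r/s)\ge0$ satisfies
$$\Delta f=-2K_NJ=-\tfrac12K_Nr^2(1-e^{-2f})\le\max\big(|K_N|r^2\big)\,f .$$
At a zero of $J$ we have $s=r>0$ and $f=0$. By the strong maximum principle, $\{J=0\}$ is open. It is also closed and is not all of $M$, so it is empty. Thus $v$ is a covering of degree one. $\blacksquare$

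The next lemma is an infinitesimal form of the Reich–Strebel inequality. That inequality underlies the uniqueness theorem in [MM], and related second variation computations appear in [MS]. We give a direct proof.

**Lemma 10.** *Let $v$ be a harmonic diffeomorphism, and let $X=\xi\partial_z+\bar\xi\partial_{\bar z}$ be a $W^{1,2}$ vector field on $M$. Then*
$$I_v(dv\,X)\ge4\int\lambda_1^2\,|\xi_{\bar z}|^2\,dA .$$

*Proof.* By density we may assume $X$ is smooth. Its flow is
$$f_\epsilon=z+\epsilon\xi+\tfrac12\epsilon^2(\xi\xi_z+\bar\xi\xi_{\bar z})+O(\epsilon^3).$$
The Beltrami coefficient $\nu=\partial_{\bar z}f_\epsilon/\partial_zf_\epsilon$ is therefore
$$\nu=\epsilon\,\xi_{\bar z}+\epsilon^2\nu_2+O(\epsilon^3),\qquad 2\nu_2=(\bar\xi\xi_{\bar z})_{\bar z}+\xi\xi_{z\bar z}-\xi_z\xi_{\bar z}.$$
The energy of $v\circ f_\epsilon^{-1}$ is the energy of $v$ for the conformal structure $|dz+\nu\,d\bar z|^2$. Explicitly,
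$$E(v\circ f_\epsilon^{-1})=\int\frac{(1+|\nu|^2)\,e-4\operatorname{Re}(\Phi\nu)}{1-|\nu|^2}\,dx\,dy .$$
Comparing the coefficients of $\epsilon^2$ gives
$$I_v(dv\,X)=4\int e\,|\xi_{\bar z}|^2dx\,dy-8\operatorname{Re}\int\Phi\nu_2\,dx\,dy. \tag{16}$$
If $\Phi\equiv0$, the lemma follows from (14).

Otherwise put $w=\sqrt\Phi\,\xi$. Away from the finitely many zeros of $\Phi$, this is a function defined up to sign. Since $\Phi$ is holomorphic,
$$2\Phi\nu_2=(\Phi\bar\xi\xi_{\bar z})_{\bar z}+(\Phi\xi\xi_{\bar z})_z-2w_zw_{\bar z}.$$
The first two terms integrate to zero, because $\Phi\bar\xi\xi_{\bar z}\,dz$ and $\Phi\xi\xi_{\bar z}\,d\bar z$ are globally defined smooth 1-forms.

The form $w\,d\bar w$ is single valued, and it is bounded near the zeros of $\Phi$. Apply Stokes' theorem outside small discs around these zeros, and shrink the discs. This gives $\int|w_z|^2dx\,dy=\int|w_{\bar z}|^2dx\,dy$. Hence
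$$\Big|\int\Phi\nu_2\,dx\,dy\Big|=\Big|\int w_zw_{\bar z}\,dx\,dy\Big|\le\int|w_{\bar z}|^2dx\,dy=\int|\Phi|\,|\xi_{\bar z}|^2dx\,dy .$$
Insert this in (16) and use (14). $\blacksquare$

**Proposition 11.** *There are $\varepsilon_1,c_1,\Lambda>0$ such that every diffeomorphism $u$ with $S_4\le\varepsilon_1$ satisfies*
$$I_u(V)\ge c_1H. \tag{17}$$
*If $u$ is also normalized, then*
$$\lambda_1\ge\Lambda^{-1},\qquad\|u\|_{C^{1,1/2}}\le\Lambda. \tag{18}$$

*Proof.* Statement (18) follows from Lemma 9 by contradiction.

Suppose that (17) fails for all choices of $\varepsilon_1$ and $c_1$. Then there are $u_n$ with $S_4(u_n)\to0$ and $I_{u_n}(V_n)<H_n/n$. In particular $H_n>0$. By conformal invariance we may assume the $u_n$ are normalized. By Lemma 9 we may assume that $u_n\to v$ in $C^1$, where $v$ is a harmonic diffeomorphism.

Put $Y_n=V_n/H_n^{1/2}$, so that
$$\int|\nabla Y_n|^2dA+\int|Y_n|^2d\mu_n=1 .$$
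The functions $r_n$ lie between two positive constants. As $\mathbb R^m$-valued maps, the $Y_n$ satisfy $dY_n=\nabla Y_n+\mathrm{II}(du_n,Y_n)$, so they are bounded in $W^{1,2}$. A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to a section $Y$ of $v^*TN$.

By lower semicontinuity, $I_v(Y)\le0$. Moreover $Y\ne0$, because
$$\frac1n>I_{u_n}(Y_n)\ge1-C\int|Y_n|^2d\mu_n .$$
By Lemma 10 and Weyl's lemma, $Y=dv\,X$ for a holomorphic vector field $X$.

The flow of $X$ is conformal, so precomposition with it preserves the energy of every map. Differentiating at $u_n$ gives
$$0=\int\langle\tau(u_n),du_nX\rangle\,dA=H_n^{1/2}\int\langle Y_n,du_nX\rangle\,d\mu_n .$$
Divide by $H_n^{1/2}$ and let $n\to\infty$. We obtain $\int|Y|^2d\mu_v=0$, a contradiction. $\blacksquare$

## 7. Convergence

We prove Theorem 1(b) and (c) together. Let $\mathcal K\subset\operatorname{Diff}(M,N)$ be a compact set of initial maps, all with $\mu(M)\le A_0$. We show that the solutions converge exponentially, uniformly over $\mathcal K$.

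*Step 1: the speed stays small.* Recall that $S_2^2\le A_0S_4$. By Lemma 7 and (17), there is $\varepsilon_2\in(0,\varepsilon_1]$ such that $S_4\le\varepsilon_2$ implies
$$S_2\le\varepsilon_0,\qquad S_2'\le-c_1H,\qquad S_4'\le CH. \tag{19}$$
Put $\Psi=S_4+(C/c_1)S_2$, with $C$ as in (19). Then $\Psi'\le0$ whenever $\Psi\le\varepsilon_2$. So the condition $\Psi<\varepsilon_2$ is preserved by the flow. By Corollary 8, every solution eventually satisfies it.

The sets $\{u_0\in\mathcal K:\Psi(t)<\varepsilon_2\}$ are open in $\mathcal K$ by continuous dependence. They increase with $t$ and cover $\mathcal K$. Hence there is a single time $t_0$ such that $S_4\le\varepsilon_2$ for all $t\ge t_0$ and all $u_0\in\mathcal K$.

*Step 2: exponential decay.* Since $H\ge S_2$, (19) gives, for $t\ge t_0$,
$$S_2(t)\le e^{-c_1(t-t_0)},\qquad\int_t^\infty H\,dt'\le c_1^{-1}e^{-c_1(t-t_0)}. \tag{20}$$
By (6), $\|\partial_tr\|^2_{L^2(dA)}\le2H$. Applying Cauchy–Schwarz on unit time intervals and summing, we get
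$$\int_t^\infty\|\partial_tr\|_{L^2(dA)}\,dt'\le Ce^{-c_1(t-t_0)/2}.$$
Together with continuous dependence on finite time intervals, this shows that
$$\{r(\cdot,t):u_0\in\mathcal K,\ t\ge0\}\ \text{ is precompact in }L^2(dA). \tag{21}$$

*Step 3: time-independent bounds.* From here on, constants may depend on $\mathcal K$. In positive genus, (18) applies directly to $u(t)$ for $t\ge t_0$.

On the sphere, write $u(t)=\tilde u\circ f$, where $\tilde u$ is normalized and $f$ is a Möbius transformation. We claim that these $f$, for $t\ge t_0$ and $u_0\in\mathcal K$, lie in a compact subset of the Möbius group.

If not, some sequence $f_n$ of them converges to a constant, locally uniformly away from one point. Then $|df_n|\to0$ almost everywhere. By (18) for $\tilde u_n$, the corresponding functions $r_n$ satisfy $r_n\le C|df_n|$. So $r_n\to0$ almost everywhere, and by (21) a subsequence tends to zero in $L^2(dA)$. This contradicts (2) and proves the claim.

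In every genus we thus have $\lambda_1\ge C^{-1}$ and $\|u(t)\|_{C^{1,1/2}}\le C$ for all $t\ge t_0$ and $u_0\in\mathcal K$. Lemma 5 bounds every $C^k$ norm for $t\ge t_0+1$. Continuous dependence bounds them on $[0,t_0+1]$.

*Step 4: conclusion.* By (20) and the lower bound on $r$,
$$\|\partial_tu\|_{L^2(dA)}\le Ce^{-c_1t/2}.$$
By Step 3 and (1), all spatial derivatives of $\partial_tu$ are uniformly bounded. The interpolation inequality $\|f\|_{C^k}\le C\|f\|_{L^2}^{1/2}\|f\|_{W^{2k+4,2}}^{1/2}$ then gives
$$\|\partial_tu\|_{C^k}\le C_ke^{-c_1t/4}.$$
So $u(t)$ converges smoothly to a map $u_\infty$ at the rate $c=c_1/4$, uniformly for $u_0\in\mathcal K$. The limit has degree one and $\lambda_1>0$, so it is a diffeomorphism. It is harmonic because $\tau(u)=r^2\partial_tu\to0$. The constant $c_1$ depends only on $M$, $N$ and $A_0$. By (2), this proves (b).

Uniform convergence shows that $(u_0,t)\mapsto u(t)$ is continuous on $\mathcal K\times[0,\infty]$ for every compact $\mathcal K$. Since $\operatorname{Diff}(M,N)$ is metrizable, the map is continuous on $\operatorname{Diff}(M,N)\times[0,\infty]$. Harmonic diffeomorphisms are stationary solutions, and equivariance was noted in §2. This proves (c) and completes the proof of Theorem 1. $\blacksquare$
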